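\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Riemann's existence theorem in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We give a deterministic algorithm that computes a Belyi map of degree $d$
from its monodromy, in time polynomial in $d$ and the degree of its field
of moduli. Equations over $\C$ are obtained to $D$ binary digits in time
polynomial in $d$ and $D$ alone. Both results extend to covers of the line
with any number of Gaussian rational branch points. The algorithm solves a
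linear system in the coefficients of local power series, which we control
by H\"ormander's estimate and a lower bound for the Faltings height.
\end{abstract}
\maketitle

\section{Introduction}
Let $d\ge2$, and let $\sigma_0,\sigma_1\in S_d$ generate a transitive
group. By Riemann's existence theorem, there is a compact Riemann surface
$X$ with a map $\varphi:X\to\PP^1$ of degree $d$, unramified outside
$\{0,1,\infty\}$, whose monodromy around $0$ and $1$ is given by
$\sigma_0$ and $\sigma_1$. The pair $(X,\varphi)$ is called a Belyi map.
It can be defined over $\overline\Q$, and Belyi \cite{belyi} showed that
every curve over $\overline\Q$ arises in this way. We write $K_0$ for the
field of moduli of $(X,\varphi)$, so that $[K_0:\Q]$ is the number of its
Galois conjugates.

The problem of passing from the permutations to an equation goes back at
least to Atkin and Swinnerton-Dyer \cite{asd}, and was made prominent by
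Grothendieck \cite{esquisse}; see the survey of Sijsling and Voight
\cite{sv}. The direct approach expresses the ramification as a system of
polynomial equations. That system sees only the cycle types of the
permutations, so it may have exponentially many solutions. Newton's method
can isolate the right one, as in \cite{cg,bbbk}, but it needs a
sufficiently good starting point.

A second approach, descended from Hejhal's method for Maass forms
\cite{hejhal}, solves linear equations for the power series coefficients of
modular forms. It was developed by Voight and Willis \cite{vw}, by Klug,
Musty, Schiavone, Sijsling and Voight \cite{kmsv}, and by Berghaus, Monien
and Radchenko \cite{bmr}, among others. It is very successful in practice,
but its error analysis is heuristic, and the answers are verified
afterwards. To our knowledge, no algorithm for general Belyi maps has been
shown to run in polynomial time, either numerically or exactly. We prove
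the following.

\begin{theorem}\label{thm:belyi}
There is a deterministic algorithm that, given $\sigma_0$ and $\sigma_1$,
computes a number field $K\subset\C$ containing $K_0$, with
$[K:K_0]\le d$, and a polynomial $F\in K[x,Y]$ such that $(X,\varphi)$ is
isomorphic to the smooth projective model of $F=0$ with the function $x$.
The algorithm uses
$$
\bigl(d\,[K_0:\Q]\bigr)^{O(1)}
$$
bit operations, and the coefficients of $F$ have absolute logarithmic
height at most $d^{O(1)}$. The monodromy of all Galois conjugates of
$(X,\varphi)$ can be listed within the same time bound.
\end{theorem}

The degree $[K_0:\Q]$ need not be known in advance. Every field of
definition contains $K_0$, so any answer that presents its field by the
list of coefficients of a minimal polynomial has length at least
$[K_0:\Q]$. Thus the running time is polynomial in the length of the input
plus that of the shortest such answer. It is polynomial in $d$ alone when
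$K_0=\Q$, and it is always at most $\exp(O(d\log d))$.

The idea is to compute the whole space $V$ of square-integrable holomorphic
functions on the punctured cover. We cover $X$ by polynomially many discs,
take an unknown truncated power series on each, and ask that the series
nearly agree where the discs overlap. The danger with such a system is that
it might have approximate solutions far from any true one. This is ruled
out by H\"ormander's estimate for $\dbar$ \cite{hormander}, whose constant
does not depend on the cover. We allow any number of branch points, and
proceed as follows:
\begin{enumerate}
\item Theorem~\ref{thm:projection} shows that the linear system determines
$V$ with an error that decays exponentially in the order of truncation.
\item Theorem~\ref{thm:numerical} computes an equation over $\C$ to any
precision in polynomial time, regardless of the field of moduli.
\item Theorem~\ref{thm:exact} computes an exact equation over a number
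field, and implies Theorem~\ref{thm:belyi}.
\item Theorem~\ref{thm:height} gives the polynomial height bound on which
the exact algorithm depends.
\end{enumerate}
Our linear system differs from those of \cite{vw,kmsv,bmr}, and we make no
claim about those implementations. We have not tried to optimize any
exponent.

The plan of combining numerical approximation with a height bound is that
of Edixhoven, Couveignes and their collaborators \cite{ec}, who used it to
compute modular Galois representations. As for point (4), Bilu and Strambi
\cite{bs} bounded the height of a plane model of a cover, with a bound that
is not polynomial in the degree. Javanpeykar \cite{jav} obtained polynomial
bounds for the Faltings height and other Arakelov invariants of a Belyi
curve. We need to bound Taylor coefficients, and do so in
Section~\ref{sec:height} by Bost's method of slopes \cite{bost}. Our
estimate at the finite places is in the spirit of Dwork and Robba
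\cite{dr}. Like the argument of Lenstra used in \cite{jav}, it rests on a
bound for the different.

\section{Main results}\label{sec:results}
Let $d\ge2$ and $r\ge1$. Let $b_1,\ldots,b_r\in\Q(i)$ have distinct nonzero
real parts, and let $\sigma_1,\ldots,\sigma_r\in S_d$ generate a transitive
group. (An affine change of variable puts any finite subset of $\Q(i)$ in
this position.) Cut $\C$ along the vertical half-lines below the $b_j$, and
glue $d$ copies of the cut plane so that crossing the $j$th cut from left
to right leads from sheet $m$ to sheet $\sigma_j(m)$. After compactifying,
we obtain a connected Riemann surface $X$, of genus $g$ say, and a function
$x:X\to\PP^1$ of degree $d$ that is unramified outside
$B=\{b_1,\ldots,b_r,\infty\}$. Put $X^\circ=X\setminus x^{-1}(B)$, and let
$P_m$ be the point above $0$ on sheet $m$.

Let $L$ be the sum of $d$ and the bit lengths of the $b_j$. All implied
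constants are absolute and effective, and time is measured in bit
operations. The letter $C$ denotes a positive quantity bounded by
$\exp(L^{O(1)})$, not necessarily the same at each occurrence.

Let $K$ be the fixed field of the automorphisms of $\C$ that fix every
$b_j$ and preserve the isomorphism class of $(X,x,P_1)$. This is a number
field. The triple $(X,x,P_1)$ has no nontrivial automorphisms, so by Weil's
criterion \cite{weil} it has a model over $K$. A subfield of $\C$ of finite
degree is presented by the minimal polynomial of a generator, together with
an approximation that isolates the generator.

We say that an algebraic number has \emph{small height} if its absolute
logarithmic height is at most $L^{O(1)}$. This property is preserved by
taking quotients. It is also preserved by evaluating a polynomial over $\Z$
whose degree and number of variables are $L^{O(1)}$ and whose coefficients
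have absolute sum at most $C$, such as a determinant of size $L^{O(1)}$.

Write $dA_t$ for Lebesgue measure in a coordinate $t$, pulled back to $X$.
Let $V$ be the space of holomorphic functions $y$ on $X^\circ$ with
$$
\|y\|_X^2:=\int_{X^\circ}\frac{|y|^2\,dA_x}{(1+|x|^2)^2}<\infty.
$$
At a point of ramification index $e$, this condition allows a pole of order
at most $e-1$; see \eqref{eq:area}. Hence $V$ is the Riemann--Roch space of
the ramification divisor, which has degree $2g-2+2d$, and
\begin{equation}\label{eq:dim}
\nu:=\dim V=2d+g-1.
\end{equation}

Lemma~\ref{lem:atlas} provides $O(L^2)$ coordinates $t$ on $\PP^1$. By a
\emph{chart} $\alpha$ we mean one of these, $t_\alpha$, together with a
connected component of $\{|t_\alpha|<32\}$ in $X$. On that component we fix
a coordinate $\tau_\alpha$ with $\tau_\alpha^{e_\alpha}=t_\alpha$, where
$1\le e_\alpha\le d$. For $\rho\le32$, let $U_\alpha(\rho)$ be the part of
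the component where $|t_\alpha|<\rho$. We call $\alpha$ \emph{regular} if
its centre $\tau_\alpha=0$ does not lie above $B$; in that case
$e_\alpha=1$. Let $\mathcal P$ be the set of pairs $(\alpha,\beta)$ of
distinct charts such that $\beta$ is regular and
$U_\beta(4)\subseteq U_\alpha(8)$. By Lemma~\ref{lem:atlas}:
\begin{itemize}
\item the sets $U_\alpha(1)$ cover $X$;
\item if $\alpha\ne\beta$ and $U_\alpha(2)$ meets $U_\beta(2)$, then
$(\alpha,\beta)$ or $(\beta,\alpha)$ lies in $\mathcal P$;
\item each $P_m$ is the centre of a chart with $\tau_\alpha=x/\delta$,
where $C^{-1}\le\delta\le1$.
\end{itemize}

Let $H$ be the Hilbert space of square-summable families
$a=(a_{\alpha,k})$, indexed by the charts $\alpha$ and the integers
$k>-e_\alpha$, and denote its norm by $\|\cdot\|$. To $a$ we attach the
series
$$
f_\alpha=\sum_{k>-e_\alpha}a_{\alpha,k}\tau_\alpha^k.
$$
By Lemma~\ref{lem:coefficients}, taking Laurent expansions identifies $V$
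with a subspace of $H$, on which $\|\cdot\|$ and $\|\cdot\|_X$ agree up to
a factor $C$. Let $\Pi$ be the orthogonal projection onto $V$.

For an integer $M\ge1$, let $H_M$ be the subspace where $a_{\alpha,k}=0$
for $k>e_\alpha M$, and let $T_M$ be the orthogonal projection onto it. For
$a\in H_M$ and $(\alpha,\beta)\in\mathcal P$, write
$f_\alpha-f_\beta=\sum_{\ell\ge0}c_{\alpha,\beta,\ell}\tau_\beta^\ell$ on
$U_\beta(4)$. We measure the failure of the series to agree by
$$
E(a)=\Biggl(\sum_{(\alpha,\beta)\in\mathcal P}\sum_{\ell\ge0}
9^\ell|c_{\alpha,\beta,\ell}|^2\Biggr)^{1/2}.
$$

\begin{theorem}\label{thm:projection}
In time $(L+M)^{O(1)}$ one can compute a matrix $\Pi_M$ over $\Q(i)$,
acting on $H_M$ and extended by zero on $H_M^\perp$, such that
$\|\Pi_M-\Pi\|\le C2^{-M/2}$ in operator norm.
\end{theorem}
\begin{proof}
Put $\varepsilon=2^{-M}$. Let $a\in H_M$ and
$(\alpha,\beta)\in\mathcal P$. On $U_\beta(4)$ we have $|t_\alpha|<8$. If
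$\alpha$ is not regular then we also have $|t_\alpha|\ge C^{-1}$ there,
because the image of $U_\beta(32)$ avoids $B$ and the coordinates have bit
length $O(L)$. Hence $|f_\alpha-f_\beta|\le C8^M\|a\|$ on $U_\beta(4)$.
Since $8(3/4)^{10}<1/2$, Parseval's identity gives
\begin{equation}\label{eq:tail}
\sum_{\ell\ge10M}9^\ell|c_{\alpha,\beta,\ell}|^2
\le(3/4)^{20M}\sum_{\ell\ge0}16^\ell|c_{\alpha,\beta,\ell}|^2
\le C\varepsilon^2\|a\|^2.
\end{equation}

Consider the linear map on $H_M$ that sends $a$ to the vector of all
$3^\ell c_{\alpha,\beta,\ell}$ with $(\alpha,\beta)\in\mathcal P$ and
$\ell<10M$. Its matrix is explicit. If $\alpha$ is regular then
$\tau_\alpha$ is an affine function of $\tau_\beta$ over $\Q(i)$. Otherwise
$t_\alpha=\gamma(1+\gamma'\tau_\beta)^{\pm1}$ with
$\gamma,\gamma'\in\Q(i)$, and $\tau_\alpha^k$ is the binomial series
$\gamma^{k/e_\alpha}(1+\gamma'\tau_\beta)^{\pm k/e_\alpha}$. The set
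$\mathcal P$ and the branches of $\gamma^{1/e_\alpha}$ are read off from
the $\sigma_j$, by following a path in the disc $|t_\alpha|<8$ and
recording the cuts that it crosses. Thus in time $(L+M)^{O(1)}$ we can
compute a matrix $A$ over $\Q(i)$ that is within $\varepsilon$ of this map
in operator norm.

By \eqref{eq:tail} and Lemma~\ref{lem:gluing},
\begin{equation}\label{eq:lower}
\dist(a,V)\le C\|Aa\|+C\varepsilon\|a\|\quad\text{for }a\in H_M,
\end{equation}
and by Lemma~\ref{lem:coefficients},
\begin{equation}\label{eq:upper}
\|y-T_My\|+\|AT_My\|\le C\varepsilon\|y\|\quad\text{for }y\in V.
\end{equation}
Define $\Pi_M=(1+\varepsilon^{-1}A^*A)^{-1}$ on $H_M$. This is computed by
exact linear algebra in polynomial time. It is self-adjoint of norm at most
$1$. Moreover $\|A\Pi_M\|=\|\Pi_MA^*\|\le\varepsilon^{1/2}$, since
$s/(1+s^2/\varepsilon)\le\varepsilon^{1/2}$ for $s\ge0$. So
\eqref{eq:lower} gives $\|(1-\Pi)\Pi_M\|\le C\varepsilon^{1/2}$. For
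$y\in V$ we have
$$
y-\Pi_My=(y-T_My)+\varepsilon^{-1}\Pi_MA^*AT_My,
$$
so \eqref{eq:upper} gives $\|(1-\Pi_M)\Pi\|\le C\varepsilon^{1/2}$. The
theorem follows from the identity
$\Pi_M-\Pi=(1-\Pi)\Pi_M-\bigl((1-\Pi_M)\Pi\bigr)^*$.
\end{proof}

\begin{theorem}\label{thm:numerical}
There is a function $w$, depending only on the $b_j$ and $\sigma_j$, such
that $\C(X)=\C(x,w)$ and $w(P_m)=m$ for $1\le m\le d$, and whose minimal
polynomial $F$ over $\C(x)$ has the following properties:
\begin{itemize}
\item[(i)] $F$ lies in $\C[x,Y]$ and has degree at most $(r+1)d$ in $x$;
\item[(ii)] given $D\ge1$, a deterministic algorithm computes the
coefficients of $F$ to within $2^{-D}$ in time $(L+D)^{O(1)}$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $S:H\to\C^d$ extract the constant terms in the charts with coordinate
$x/\delta$, so that $Sy=(y(P_m))_{m}$ for $y\in V$. By
Lemma~\ref{lem:interpolation}, the restriction of $S$ to $V$ has a right
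inverse of norm at most $C$. Hence the eigenvalues of $S\Pi S^*$ are at
least $C^{-1}$. Put
$$
y=\Pi S^*(S\Pi S^*)^{-1}(1,2,\ldots,d)^{\mathsf T}\in V
\quad\text{and}\quad
w=y\prod_{j=1}^r(1-x/b_j).
$$
Then $w(P_m)=m$. By Lemma~\ref{lem:equation}, $w$ generates $\C(X)$ over
$\C(x)$, assertion (i) holds, and $F=\prod_m(Y-w_m(x))$, where $w_m$ is the
Taylor series of $w$ at $P_m$.

Replace $\Pi$ by $\Pi_M$ in the formula for $y$. Once $M$ exceeds a
suitable power of $L$, this changes $y$ by at most $C2^{-M/2}$ in $H$. By
(i), we need the product for $F$ only modulo $x^{(r+1)d+1}$, and forming it
multiplies the error by at most $C$. Taking $M=2D+L^{O(1)}$ proves (ii).
\end{proof}

For the rest of the paper, put
\begin{equation}\label{eq:n}
n=2(r+2)d^2.
\end{equation}
Let $J:H\to\C^n$ extract the coefficients of $1,x,\ldots,x^{n-1}$ in the
chart at $P_1$ with coordinate $x/\delta$. Note that $\|J\|\le C$.

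\begin{theorem}\label{thm:exact}
There is a deterministic algorithm that, given the $b_j$ and $\sigma_j$,
computes in time $(L+[K:\Q])^{O(1)}$ the field $K$, a polynomial
$F\in K[x,Y]$ and a number $w_0\in K$ with the following properties. The
polynomial $F$ is the minimal polynomial of a generator $w$ of $\C(X)$ over
$\C(x)$, the values $w(P_m)$ are distinct, $w(P_1)=w_0$, and the
coefficients of $F$ have small height.
\end{theorem}
\begin{proof}
Suppose first that we are given an integer $N\ge[K:\Q]$. We write $C_N$ for
quantities bounded by $\exp(NL^{O(1)})$. An element of $K$ of small height
has absolute value at most $C_N$.

For $I\subseteq\{0,\ldots,n-1\}$, let $J_I$ consist of the coordinates of
$J$ indexed by $I$. Call $I$ \emph{free} if $J_I(V)=\C^I$. By
Theorem~\ref{thm:height}(ii), $J$ is injective on $V$, so the maximal free
sets have $\nu$ elements. For such a set $I$, let $Z_I$ be the $n\times\nu$
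matrix whose columns span $J(V)$ and whose rows indexed by $I$ form the
identity. By Theorem~\ref{thm:height}(i) and Cramer's rule, its entries lie
in $K$ and have small height. Thus $\|Z_I\|\le C_N$, and
Theorem~\ref{thm:height}(ii) yields
\begin{equation}\label{eq:pivot}
\|y\|\le C_N\|Jy\|=C_N\|Z_IJ_Iy\|\le C_N\|J_Iy\|\quad\text{for }y\in V.
\end{equation}

For any $I$, put $G_I=J_I\Pi J_I^*$. If $I$ is not free then $\det G_I=0$.
If $I$ is a maximal free set then the eigenvalues of $G_I$ are at least
$C_N^{-1}$, by \eqref{eq:pivot}. The same bound holds for every free set,
on passing to a principal submatrix. So $\det G_I\ge C_N^{-1}$ whenever $I$
is free, and Theorem~\ref{thm:projection} with $M=NL^{O(1)}$ lets us decide
whether a given set is free. Testing the indices one at a time, we find a
maximal free set $I$. Then
$$
Z_I=J\Pi J_I^*G_I^{-1},
$$
so we can compute $Z_I$ to within $2^{-D}$ in time $(L+N+D)^{O(1)}$. By
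Lemma~\ref{lem:recognition}, we obtain the field $K_1\subseteq K$ generated
by the $b_j$ and the entries of $Z_I$, with exact expressions for these
numbers.

Let $y_1,\ldots,y_\nu\in V$ correspond to the columns of $Z_I$. By
Lemma~\ref{lem:interpolation}, for $m\ne m'$ the polynomial
$\sum_k(y_k(P_m)-y_k(P_{m'}))\lambda^k$ in $\lambda$ is nonzero. Hence for
some integer $\lambda\in[1,\nu d^2]$, the function $y=\sum_k\lambda^ky_k$
takes distinct values at the $P_m$. For each $\lambda$ in turn we know $Jy$
exactly, so we can solve the linear system \eqref{eq:relation} of
Lemma~\ref{lem:equation} over $K_1$. We stop when its solutions are the
multiples of a single polynomial $F$, monic in $Y$, with $F(0,Y)$
squarefree. By that lemma, this happens exactly when the $y(P_m)$ are
distinct, and then $F$ is the minimal polynomial of a generator $w$. Its
coefficients have small height by Cramer's rule, and $w_0=y(P_1)$ lies in
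$K_1$. Thus $(X,x,P_1)$ is defined over $K_1$, and so $K_1=K$. The
procedure takes time $(L+N)^{O(1)}$.

If no bound is given, we run the procedure for $N=1,2,4,\ldots$, abandoning
any run that fails or exceeds its time bound. We accept an output
$(K_1,F,w_0)$ only if the following conditions hold: $K_1$ contains the
$b_j$ and has degree at most $N$; $F$ is monic of degree $d$ in $Y$;
$F(0,Y)$ is squarefree and vanishes at $w_0$; and the cover defined by $F$,
with the point $(0,w_0)$, is isomorphic to $(X,x,P_1)$. We test the last
condition with Lemma~\ref{lem:monodromy}. By transitivity, there is at most
one labelling of the roots of $F(0,Y)$ that gives $w_0$ the label $1$ and
carries the computed permutations to the $\sigma_j$, and it is found by a
graph search.

If an output is accepted then $K\subseteq K_1$, so $N\ge[K:\Q]$ and the
analysis above applies to that run. Conversely, the first run with
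$N\ge[K:\Q]$ is accepted. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:belyi}]
Apply Theorem~\ref{thm:exact} to the two given permutations, with $b_1=-1$,
$b_2=1$ and $\varphi=(x+1)/2$, and replace $F(x,Y)$ by $F(2x-1,Y)$. Here
$L=d+O(1)$. An automorphism of $\C$ that fixes $K_0$ sends $(X,x,P_1)$ to a
triple isomorphic to some $(X,x,P_m)$, so $[K:K_0]\le d$. To list the
conjugates, apply Lemma~\ref{lem:monodromy} to the output of
Theorem~\ref{thm:exact} under each embedding of $K$ in $\C$.
\end{proof}

\section{Bounding the height}\label{sec:height}
In this section we show that the Taylor coefficients of a suitable basis of
$V$ have small height. We do this by realizing $V$ as a space of
holomorphic differentials on a double cover of $X$.

For a place $v$ of a number field $K'$, let $|\cdot|_v$ extend the usual
absolute value of $\Q_v$, and put $\mu_v=[K'_v:\Q_v]/[K':\Q]$. Let $X'$ be
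a curve of genus $g'\ge1$ over $K'$ with a regular semistable model
$\mathcal X'$, and let $W=H^0(X',\Omega^1)$. At the finite places, give $W$
the norms defined by the lattice
$H^0(\mathcal X',\omega_{\mathcal X'/\cO_{K'}})$. At the infinite places,
put $\|\omega\|_v^2=\frac i2\int\omega\wedge\overline\omega$. For any
nonzero $\xi\in\bigwedge^{g'}W$, the stable Faltings height of $X'$ is
$$
h_{\mathrm F}(X')=-\sum_v\mu_v\log\|\xi\|_v.
$$
We use the theorem of Bost that
\begin{equation}\label{eq:bost}
h_{\mathrm F}(X')\ge-c_0g'
\end{equation}
for an explicit absolute constant $c_0$; see \cite[Appendix]{gr} for a
proof, and also \cite[Theorem~1.1.1]{jav}.

\begin{theorem}\label{thm:height}
With $n$ and $J$ as in Section~\ref{sec:results}:
\begin{itemize}
\item[(i)] $J(V)$ is spanned by vectors in $K^n$ whose coordinates have
small height;
\item[(ii)] $\|y\|_X\le\exp\bigl([K:\Q]L^{O(1)}\bigr)\|Jy\|$ for every
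$y\in V$.
\end{itemize}
\end{theorem}
\begin{proof}
Choose an integer $q>\max_j|b_j|$, with $\log q=O(L)$, such that
$q/b_j\in\Z[i]$ for every $j$. Put $u=x/q$, and let $X'$ be the smooth
projective curve over $K$ obtained by adjoining $z=\sqrt{1-u^4}$ to $K(X)$.
The map $X'\to X$ is ramified exactly at the $4d$ points where $u^4=1$.
Thus $X'$ is geometrically connected, of genus $g'=2g-1+2d$. Since
$2g-2\le(r-1)d$, we have $2g'-2<n$.

The function $u:X'\to\PP^1$ has degree $2d$. Its branch points lie among
$\infty$, the $b_j/q$ and the fourth roots of unity, so none of them
satisfies $|u|_v<1$ at a finite place $v$.

The differential $du/z$ is holomorphic and nowhere zero on the smooth genus
one curve $z^2=1-u^4$. That curve is unramified above $B$, so the divisor
of $du/z$ on $X'$ is the pullback of the ramification divisor of
$x:X\to\PP^1$. Hence $y\mapsto y\,du/z$ embeds $V$ in the space of
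holomorphic differentials on $X'$ that are odd under $z\mapsto-z$. This
space has dimension $g'-g=\nu$, by \eqref{eq:dim}, so the embedding is
onto.

Let $P^\pm\in X'(K)$ be the points above $P_1$ with $z=\pm1$. Expand
$\omega\in H^0(X',\Omega^1)$ at $P^\pm$ as $\sum_ka_k^\pm u^k\,du$, and put
$$
\Phi(\omega)=(a_k^+,a_k^-)_{0\le k<n}.
$$
The map $\Phi$ is defined over $K$, and it is injective because $n>2g'-2$.

Choose a finite extension $K'$ of $K$ over which $X'$ has semistable
reduction, and use the notation preceding the theorem. Give $(K')^{2n}$ and
its exterior powers the maximum norm at finite places and the Euclidean
norm at infinite places. Let $\xi'=(\bigwedge^{g'}\Phi)(\xi)$ be the
Pl\"ucker vector of $\Phi(W)$. Its height
$h(\xi')=\sum_v\mu_v\log\|\xi'\|_v$ is nonnegative by the product formula.
Setting $\Delta_v=\|\xi'\|_v/\|\xi\|_v$, we have
\begin{equation}\label{eq:slope}
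h(\xi')+h_{\mathrm F}(X')=\sum_v\mu_v\log\Delta_v.
\end{equation}

At a finite place, Lemma~\ref{lem:padic} shows that $\Phi$ has norm at most
$|(2d)!^n\,n!|_v^{-1}$. Therefore
\begin{equation}\label{eq:finite}
\sum_{v\nmid\infty}\mu_v\log\Delta_v\le g'\log\bigl((2d)!^n\,n!\bigr)
\le L^{O(1)}.
\end{equation}
At an infinite place, $u$ is unramified above the disc $|u|<\rho$, where
$\rho=\min_j|b_j|/q\ge C^{-1}$. Integrating over the two lifts of this disc
that contain $P^\pm$ gives
$$
\pi\sum_{k\ge0}\bigl(|a_k^+|_v^2+|a_k^-|_v^2\bigr)\frac{\rho^{2k+2}}{k+1}
\le\|\omega\|_v^2.
$$
So the $g'$ singular values of $\Phi$ at $v$ are at most $C$. Their product
is $\Delta_v$, and hence
\begin{equation}\label{eq:infinite}
\log\Delta_v\le L^{O(1)}\quad\text{for }v\mid\infty.
\end{equation}

From \eqref{eq:bost}--\eqref{eq:infinite} we get $h(\xi')\le L^{O(1)}$. The
reduced echelon basis of $\Phi(W)$ has coordinates in $K$. Up to sign they
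are ratios of coordinates of $\xi'$, so they have small height. Now
consider the linear map
$$
(a_k^+,a_k^-)_k\longmapsto
\sqrt{1-u^4}\,\sum_{k<n}\frac{a_k^+-a_k^-}2u^k\pmod{x^n},
\quad\text{where }u=x/q.
$$
Its matrix has rational entries of small height. It sends $\Phi(\omega)$ to
$Jy$, where $y\,du/z$ is the odd part of $\omega$. Applying it to the
echelon basis proves (i).

For (ii), consider the places $v$ of $K'$ above the given embedding
$K\subset\C$. They all have the same value $\Delta$ of $\Delta_v$, and
their weights $\mu_v$ have sum $\mu\ge1/[K:\Q]$. By \eqref{eq:bost}, the
left side of \eqref{eq:slope} is at least $-c_0g'$. Bounding the other
places by \eqref{eq:finite} and \eqref{eq:infinite}, we find that
$\mu\log\Delta\ge-L^{O(1)}$. Since every singular value is at most $C$, the
least singular value of $\Phi$ at these places is at least
$\exp(-[K:\Q]L^{O(1)})$.

Finally, for $y\in V$ we have $\|\Phi(y\,du/z)\|\le C\|Jy\|$. We also have
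$\|y\|_X\le C\|y\,du/z\|_v$, because $|z|^2\le(1+|x|^2)^2$. Together these
prove (ii).
\end{proof}

\section{Lemmas}
\begin{lemma}\label{lem:atlas}
In time $L^{O(1)}$ one can find $O(L^2)$ coordinates $t$ on $\PP^1$, each
of the form $(x-c)/s$ or $s/x$, where $c\in\Q(i)$ and $s\in2^{\Z}$ have bit
length $O(L)$, such that the discs $U_t(\rho)=\{|t|<\rho\}$ satisfy the
following:
\begin{itemize}
\item[(i)] the $U_t(1)$ cover $\PP^1$, and one of the coordinates is
$x/\delta$ with $\delta\le1$;
\item[(ii)] $U_t(32)$ contains no point of $B$, except possibly its centre
$t=0$;
\item[(iii)] if $t\ne t'$ and $U_t(2)$ meets $U_{t'}(2)$ then, after
interchanging $t$ and $t'$ if necessary, the centre of $t'$ is not in $B$
and $U_{t'}(4)\subseteq U_t(8)$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose powers of two $\delta\le1$ and $R\ge1$, of bit length $O(L)$, such
that the points $0,b_1,\ldots,b_r$ are at least $1000\delta$ apart and
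$R\ge1000\max_j|b_j|$. We take the coordinates $R/x$, $x/\delta$ and
$(x-b_j)/\delta$, and add further ones as follows.

Put $\kappa(c)=\min_j|c-b_j|$, and start from the closed square
$[-R,R]^2$. Given a square with centre $c$ and side $s$, discard it if it
lies in one of the discs $|x-b_j|<\delta$. Otherwise, add the coordinate
$(x-c)/s$ if $s\le\kappa(c)/100$, and divide the square into four if not. A
square that is divided lies within $101s$ of some $b_j$. So there are
$O(r)$ such squares of each size, and they have $s>\delta/102$. This gives
$O(rL)$ coordinates in all, and (i) and (ii) are clear.

For (iii), the discs $U_t(2)$ centred at points of $B$ are disjoint. Every
other coordinate has the form $t'=(x-c)/s$ with $s\le\kappa(c)/100$. If
both coordinates have this form, let $t'$ be the one with the smaller $s$;
the inclusion then follows from the triangle inequality. If
$t=(x-b_j)/\delta$ then $|c-b_j|<2\delta+2s$, which gives
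$|c-b_j|+4s<3\delta$. If $t=R/x$ then $|c|+2s>R/2$, which gives
$|c|-4s>R/3$. In both cases $U_{t'}(4)\subseteq U_t(3)$.
\end{proof}

\begin{lemma}\label{lem:coefficients}
For $y\in V$ we have $C^{-1}\|y\|_X\le\|y\|\le C\|y\|_X$, and
$$
\|y-T_My\|+E(T_My)\le C2^{-M}\|y\|\quad\text{for all }M\ge1.
$$
\end{lemma}
\begin{proof}
Fix a chart, and drop it from the notation. On $U(32)$, the measures $dA_t$
and $(1+|x|^2)^{-2}dA_x$ agree up to a factor $C$. The powers of $\tau$ are
orthogonal, $\tau^k$ is square-integrable exactly when $k>-e$, and
\begin{equation}\label{eq:area}
\int_{U(\rho)}\Bigl|\sum_{k>-e}a_k\tau^k\Bigr|^2dA_t
=2\pi e\sum_{k>-e}|a_k|^2\frac{\rho^{2+2k/e}}{2+2k/e}.
\end{equation}
For $\rho=1$ the right side is at most $\pi e^2\sum|a_k|^2$. Since the sets
$U_\alpha(1)$ cover $X$, this gives $\|y\|_X\le C\|y\|$. For $\rho=2$ the
right side is at least $\sum|a_k|^2$, because $2^s\ge s$ for $s>0$. This
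gives $\|y\|\le C\|y\|_X$.

In the same way, taking $\rho=32$ shows that the coefficients of $y$
satisfy $\sum_k|a_k|^216^{2k/e}\le C\|y\|^2$. This bounds $\|y-T_My\|$. By
Cauchy--Schwarz, it also gives
$$
\sum_{k>eM}|a_k|8^{k/e}\le C\|y\|\Bigl(\sum_{k>eM}4^{-k/e}\Bigr)^{1/2}
\le C2^{-M}\|y\|.
$$
So each truncated series is within $C2^{-M}\|y\|$ of $y$ on $U(8)$. For
$(\alpha,\beta)\in\mathcal P$, the two truncated series therefore differ by
at most $C2^{-M}\|y\|$ on $U_\beta(4)$. Parseval's identity on the circle
$|\tau_\beta|=3$ now bounds $E(T_My)$.
\end{proof}

The next lemma is H\"ormander's estimate \cite{hormander} in one variable.
We recall the proof to make clear that nothing in it depends on the cover.
Write $\dbar=\partial/\partial\bar x$.

\begin{lemma}\label{lem:hormander}
Let $\eta$ be a smooth function on $X^\circ$ for which the right side below
is finite. Then there is a smooth function $v$ on $X^\circ$ with
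$\dbar v=\eta$ and
$$
\int_{X^\circ}\frac{|v|^2\,dA_x}{1+|x|^2}
\le\int_{X^\circ}|\eta|^2(1+|x|^2)\,dA_x.
$$
\end{lemma}
\begin{proof}
Put $\psi=\log(1+|x|^2)$, and work in $L^2(X^\circ,e^{-\psi}dA_x)$. Since
$x$ is a local coordinate everywhere on $X^\circ$, the formal adjoint of
$\dbar$ is $\vartheta=-\partial/\partial x+\partial\psi/\partial x$. We
have $\dbar\vartheta-\vartheta\dbar=(1+|x|^2)^{-2}$. Thus, for
$\phi\in C_c^\infty(X^\circ)$,
$$
\|\vartheta\phi\|^2=\|\dbar\phi\|^2+\|(1+|x|^2)^{-1}\phi\|^2,
$$
and so
$|\langle\phi,\eta\rangle|\le\|\vartheta\phi\|\,\|(1+|x|^2)\eta\|$. By the
Hahn--Banach and Riesz theorems, there is a $v$ with
$\|v\|\le\|(1+|x|^2)\eta\|$ and
$\langle\vartheta\phi,v\rangle=\langle\phi,\eta\rangle$ for all $\phi$.
Then $\dbar v=\eta$ as distributions, and $v$ is smooth by ellipticity.
\end{proof}

In the next two proofs, $\chi$ is a fixed smooth function on $[0,\infty]$
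with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on
$[\frac32,\infty]$.

\begin{lemma}\label{lem:gluing}
For every $M\ge1$ and $a\in H_M$ we have $\dist(a,V)\le CE(a)$, where $C$
does not depend on $M$.
\end{lemma}
\begin{proof}
For $(\alpha,\beta)\in\mathcal P$, Cauchy--Schwarz gives
$|f_\alpha-f_\beta|\le2E(a)$ on $U_\beta(2)$. So this bound holds on
$U_\alpha(2)\cap U_\beta(2)$ for any two charts.

Extend $\chi(|t_\alpha|)$ by zero from $U_\alpha(2)$ to $X$. The sum of
these functions is at least $1$. Dividing by it gives a partition of unity
$(\chi_\alpha)$ with $|\dbar\chi_\alpha|\le C$. Each $\dbar\chi_\alpha$
vanishes for $|x|>C$, where only the charts above $\infty$ are present.

Put $f=\sum_\alpha\chi_\alpha f_\alpha$ on $X^\circ$. On
$U_\alpha(2)\cap X^\circ$ we have
$$
f-f_\alpha=\sum_\beta\chi_\beta(f_\beta-f_\alpha)
\quad\text{and}\quad
\dbar f=\sum_\beta(f_\beta-f_\alpha)\dbar\chi_\beta.
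$$
Hence $|f-f_\alpha|\le2E(a)$ and $|\dbar f|\le CE(a)$ there. By
Lemma~\ref{lem:hormander}, there is a $v$ with $\dbar v=\dbar f$ and
$\|v\|_X\le CE(a)$. The function $y=f-v$ is holomorphic on $X^\circ$ and
square-integrable, so it lies in $V$. Finally, \eqref{eq:area} with
$\rho=2$ gives
$$
\|a-y\|^2\le\sum_\alpha\int_{U_\alpha(2)}|f_\alpha-f+v|^2\,dA_{t_\alpha}
\le CE(a)^2.
$$
\end{proof}

\begin{lemma}\label{lem:interpolation}
For every $\lambda=(\lambda_m)\in\C^d$ there exists $y\in V$ with
$y(P_m)=\lambda_m$ for all $m$ and $\|y\|\le C\|\lambda\|$.
\end{lemma}
\begin{proof}
Let $f$ equal $\lambda_m\chi(|x|/\delta)$ on the lift of the disc
$|x|<2\delta$ that contains $P_m$, and $0$ elsewhere. The function
$\eta=x^{-1}\dbar f$ is smooth, and is supported where
$\delta\le|x|\le\frac32\delta$. Take $v$ as in Lemma~\ref{lem:hormander},
and put $y=f-xv$. Then $y$ is holomorphic on $X^\circ$, and
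$y(P_m)=\lambda_m$. Since $|x|^2\le1+|x|^2$, we have
$\|xv\|_X\le C\|\lambda\|$. So $\|y\|_X\le C\|\lambda\|$, and
Lemma~\ref{lem:coefficients} completes the proof.
\end{proof}

\begin{lemma}\label{lem:equation}
Let $\mathcal F$ be the space of polynomials $\sum_{k=0}^dc_k(x)Y^k$ with
$\deg c_k\le(r+1)(d-k)$. For $y\in V$, put $w=y\prod_j(1-x/b_j)$, and let
$w_m(x)$ be the Taylor series of $w$ at $P_m$. Then
$F=\prod_m(Y-w_m(x))$ is a solution $G$ of the linear system
\begin{equation}\label{eq:relation}
G\in\mathcal F,\qquad G(x,w_1(x))\equiv0\pmod{x^n}.
\end{equation}
If the $y(P_m)$ are distinct, then $\C(X)=\C(x,w)$, $F$ is the minimal
polynomial of $w$, and every solution of \eqref{eq:relation} is a constant
multiple of $F$.
\end{lemma}
\begin{proof}
The function $w$ has poles only above $\infty$, where $w=O(|x|^{r+1})$. Its
characteristic polynomial over $\C(x)$ is $F$, which therefore lies in
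$\mathcal F$. If the values $w(P_m)=y(P_m)$ are distinct then $F$ has no
repeated root. In that case $w$ generates $\C(X)$ over $\C(x)$, and $F$ is
its minimal polynomial.

For $G\in\mathcal F$, the function $G(x,w)$ has at most $(r+1)d^2<n$ poles,
counted with multiplicity. So \eqref{eq:relation} forces $G(x,w)=0$. If $F$
is the minimal polynomial, it follows that $G=c_dF$, and $c_d$ is constant.
\end{proof}

\begin{lemma}\label{lem:padic}
Let $k$ be a finite extension of $\Q_p$, with ring of integers $\cO$. Let
$Z$ be a smooth, projective, geometrically connected curve over $k$ of
positive genus, with a regular semistable model $\mathcal Z$. Let
$u:Z\to\PP^1$ have degree $m$ and be unramified above the disc $|u|<1$ in
$\overline k$, and let $P\in Z(k)$ satisfy $u(P)=0$. If
$\omega\in H^0(\mathcal Z,\omega_{\mathcal Z/\cO})$ has the expansion
$\sum_\ell a_\ell u^\ell\,du$ at $P$, then
$$
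|a_\ell|\le|m!|^{-\ell-1}\,|\ell!|^{-1}\quad\text{for all }\ell\ge0.
$$
\end{lemma}
\begin{proof}
For $f\in k(Z)$, let $\|f\|$ be the maximum of $|f|$ over the extensions to
$k(Z)$ of the Gauss absolute value on $k(u)$. This is the largest absolute
value of a root of the characteristic polynomial of $f$ over $k(u)$, so it
is unchanged by finite extensions of $k$. We claim that
\begin{equation}\label{eq:gauss}
\|\omega/du\|\le|m!|^{-1}
\quad\text{and}\quad
\|df/du\|\le|m!|^{-1}\|f\|.
\end{equation}

Let $\pi$ be a uniformizer of $k$. Let $R$ be the local ring of $\PP^1_\cO$
at the generic point of its special fibre. It is the valuation ring of the
Gauss absolute value, and $\pi$ is a uniformizer of it. Its integral
closure in $k(Z)$ is $R'=\{f:\|f\|\le1\}$. Let $\mathfrak D$ be the
different of $R'/R$.

Choose a regular projective model $\mathcal Z'$ that dominates both
$\mathcal Z$ and the normalization of $\PP^1_\cO$ in $k(Z)$. The map to the
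normalization is an isomorphism above points of codimension one, so the
localizations of $R'$ are local rings of $\mathcal Z'$. We use three
standard facts about dualizing sheaves; see \cite[\S\S6.4, 9.2]{liu}.
First, $\omega$ is a section of $\omega_{\mathcal Z'/\cO}$, since the
global sections do not depend on the regular model. Second, by duality for
finite flat maps, the restriction of $\omega_{\mathcal Z'/\cO}$ to
$\operatorname{Spec}R'$ is $\mathfrak D^{-1}du$. Third, there is a
canonical map $\Omega^1_{\mathcal Z'/\cO}\to\omega_{\mathcal Z'/\cO}$ that
is the identity on $Z$. It follows that $\mathfrak D^{-1}$ contains
$\omega/du$, and contains $df/du$ for every $f\in R'$.

Now complete at a maximal ideal of $R'$, and let $m'\le m$ be the local
degree. The element $(\pi m')^{-1}$ has trace $\pi^{-1}$, so it is not in
the local inverse different. The fractional ideals of a discrete valuation
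ring are totally ordered, so every element of the local inverse different
has absolute value less than $|\pi m'|^{-1}$. Therefore
$$
\|\omega/du\|\le|\pi\,m!|^{-1},
\quad\text{and}\quad
\|df/du\|\le|\pi\,m!|^{-1}\ \text{ if }\|f\|\le1.
$$
By semistability, the lattice $H^0(\mathcal Z,\omega_{\mathcal Z/\cO})$
commutes with finite extensions of $k$, so we may apply these bounds over
any such extension. In this way we can scale a given $f\ne0$ to have norm
$1$, and make $|\pi|$ arbitrarily close to $1$. This proves
\eqref{eq:gauss}.

Put $f=(d/du)^\ell(\omega/du)$, so that $f(P)=\ell!\,a_\ell$ and
$\|f\|\le|m!|^{-\ell-1}$. Since $u$ is unramified above $|u|<1$, the
function $f$ has no poles there. Let $Y^m+\sum_jc_j(u)Y^{m-j}$ be its
characteristic polynomial. Then $c_j$ has no poles in $|u|<1$, and its
Gauss absolute value is at most $\|f\|^j$. Its denominator may be taken to
be a product of factors $1-u/\gamma$ with $|\gamma|\ge1$, and hence
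$|c_j(0)|\le\|f\|^j$. As $f(P)$ is a root of $Y^m+\sum_jc_j(0)Y^{m-j}$, we
conclude that $|f(P)|\le\|f\|$.
\end{proof}

The last two lemmas are standard. We include them in the form that we need.

\begin{lemma}\label{lem:recognition}
Let $\gamma_1,\ldots,\gamma_s\in\C$ have height at most $h$ and generate a
number field $K_1$ of degree at most $N$. Given $h$, $N$ and approximations
to the $\gamma_k$ with $(s+h+N)^{O(1)}$ binary digits, one can compute in
time $(s+h+N)^{O(1)}$ a presentation $K_1=\Q(\theta)$ and an expression for
each $\gamma_k$ as a polynomial in $\theta$.
\end{lemma}
\begin{proof}
Kannan, Lenstra and Lov\'asz \cite{kll} showed that the minimal polynomial
of an algebraic number can be recovered from an approximation, with
precision and time polynomial in given bounds for its degree and height.
Put $\theta_0=0$ and $\theta_k=\theta_{k-1}+\lambda_k\gamma_k$, where the
integer $\lambda_k\in[0,N^2]$ is chosen to maximize the degree of
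$\theta_k$. All the candidates have height $O(s(h+\log2N))$, so \cite{kll}
applies to them. At most $\binom N2$ choices of $\lambda_k$ fail to
generate $\Q(\theta_{k-1},\gamma_k)$, so $\theta=\theta_s$ generates $K_1$.

Now factor the minimal polynomial of $\gamma_k$ over $\Q(\theta)$, which
takes polynomial time by \cite{lenstra}. Its roots are at least
$\exp(-(h+N)^{O(1)})$ apart, so the approximations identify the linear
factor that vanishes at $\gamma_k$.
\end{proof}

\begin{lemma}\label{lem:monodromy}
Let $K_1\subset\C$ be a number field, and let $F\in K_1[x,Y]$ be monic of
degree $d$ in $Y$, with $F(0,Y)$ squarefree. In time polynomial in $L$ and
the lengths of the coefficient lists presenting $K_1$ and $F$, one can
decide whether the cover defined by $F$ is unramified outside $B$. If it
is, one can also compute the permutations of the roots of $F(0,Y)$ attached
to the $r$ cuts.
\end{lemma}
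\begin{proof}
Let $T$ denote quantities that are polynomial in the length of the input.
Let $\Sigma$ consist of the $b_j$ and the zeros of the discriminant of $F$
with respect to $Y$. By Liouville's inequality, the points of
$\Sigma\cup\{0\}$ have modulus at most $e^T$ and are at least $e^{-T}$
apart. They can be approximated in polynomial time by root finding. If
$|c|\le e^T$ and $\dist(c,\Sigma)\ge e^{-T}$, then the roots of $F(c,Y)$
likewise have modulus at most $e^T$ and are at least $e^{-T}$ apart, with a
larger $T$.

Consider a line segment consisting of such points $c$. Divide it into
steps, each of length at most $\frac14\dist(c,\Sigma)$, where $c$ is the
start of the step. Since
$\int|dx|/\dist(x,\Sigma)=O(T\,\#\Sigma)$ along the segment, polynomially
many steps suffice. The $d$ branches of $F=0$ at $c$ are holomorphic and
bounded by $e^T$ on the disc of radius $\dist(c,\Sigma)$. So the first
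$\ell$ terms of their Taylor series give their values at the end of the
step to within $O(e^T4^{-\ell})$. Those terms are computed recursively from
the roots of $F(c,Y)$. The recursion divides only by $\partial F/\partial Y$
at a root, which is at least $e^{-T}$ in modulus, so polynomial precision
suffices. Taking $\ell$ polynomially large, we can match the roots at the
two ends of the step. Thus analytic continuation along the segment takes
polynomial time.

Apply this to a small square around each point of $\Sigma\setminus B$. The
cover is unramified outside $B$ exactly when all the resulting permutations
are trivial. In that case, for each $j$ take a polygonal loop from $0$ that
rises above all of $b_1,\ldots,b_r$, descends just to the left of $b_j$,
crosses the $j$th cut, rises again and returns. It has a bounded number of
sides and meets no other cut. After a small perturbation of its vertices
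other than $0$, it stays at distance at least $e^{-T}$ from $\Sigma$.
Continuation along this loop gives the $j$th permutation.
\end{proof}

\end{document}
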